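\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\zero}{\mathbf{0}}

\begin{document}

\title{On factors of homogeneous compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For which compact spaces $Z$ is there a compact space $Y$ such that $Z\times Y$ is homogeneous?
We prove in {\sf ZFC} that every zero-dimensional compact space has this property.
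In particular $\beta\N$ and $\beta\N\setminus\N$ have it, although Kunen showed that no product of
infinite compact $F$-spaces is homogeneous. The product $Z\times Y$ can even be made a compact right
topological group. It follows that such groups need not satisfy the countable chain
condition and need not carry a right invariant probability measure.
The construction of the group adapts an idea which Koszmider and Silber used to build an indecomposable Banach space
above a given space, and homogeneity is obtained from affine actions of free products of Cantor groups.
\end{abstract}

\maketitle

\section{Introduction}

A topological space is homogeneous if its homeomorphisms act transitively on it.
Uspenskii proved in \cite{uspenskii} that for every space $Z$ there is a nonempty space $Y$ such that
$Z\times Y$ is homogeneous. If $Z$ is compact, one cannot always take $Y$ compact: by a theorem of
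Motorov, the $\sin(1/x)$-continuum is not even a retract of a homogeneous compact space
(see \cite{arh}). Motorov's obstruction comes from the arc components and says nothing about
zero-dimensional spaces. What remains is the following problem, which goes back to the work of
Arhangel'ski\u{\i} and Kunen (\cite{arh, kunen}; see \cite{arh-vm, vm} for surveys of the area).

\begin{question}\label{q-factor}
Given a zero-dimensional compact space $Z$, is there a nonempty compact space $Y$ such that
$Z\times Y$ is homogeneous? Is there such a $Y$ for $Z=\beta\N$ or for $Z=\beta\N\setminus\N$?
\end{question}

The answer was known to be positive for first countable $Z$, since then $Z^\omega$ is homogeneous
(Motorov; without compactness this is due to Dow and Pearl \cite{dow-pearl}). It was also known for retracts
of Cantor cubes (Shchepin \cite{shchepin}), and hence for products of spaces of these two kinds.
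For $\beta\N$ the known results were negative. Van Douwen showed in \cite{vd} that a compact space
of weight at most $\cc$ which maps onto $\beta\N$ has no homogeneous power. Kunen showed in \cite{kunen}
that a product of infinite compact $F$-spaces is not homogeneous, and that it stays nonhomogeneous
after multiplication by, for instance, any family of first countable compact spaces.

We answer Question \ref{q-factor} in full. It turns out that it is enough to multiply together all
zero-dimensional compact spaces below a suitable weight.

\begin{theorem}\label{main}
Let $\lambda$ be an uncountable strong limit cardinal. Let $H_\lambda$ be a product in which every nonempty
zero-dimensional compact space of weight less than $\lambda$ occurs, up to homeomorphism, exactly $\lambda$ times,
and which has no other terms. Then $H_\lambda$ is a homogeneous zero-dimensional compact space of weight $\lambda$.
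Moreover, $Z\times H_\lambda$ is homeomorphic to $H_\lambda$ for every nonempty zero-dimensional compact $Z$
of weight less than $\lambda$.
\end{theorem}
\begin{proof}
For infinite $\mu<\lambda$ the cube $\{0,1\}^\mu$ has at most $2^\mu<\lambda$ closed subsets.
So the product has $\lambda$ terms and its weight is $\lambda$. One more copy of $Z$ does not change
the number of times $Z$ occurs. Homogeneity is proved in Proposition \ref{homogeneous}.
\end{proof}

Every cardinal lies below a strong limit cardinal, so this covers all zero-dimensional compact spaces.
For example, $Y=H_{\beth_\omega}$ works for $\beta\N$, for $\beta\N\setminus\N$ and for $\omega_1+1$.

A group with a topology is \emph{right topological} if all maps $y\mapsto y\cdot z$ are continuous.
Carrying such a structure is stronger than being homogeneous. For instance, the Hilbert cube carries none,
because it has the fixed point property. The compact right topological groups which come from
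distal flows, namely those in which the elements with continuous left translation form a dense set, carry
probability measures of full support (\cite{namioka}, see also \cite{milnes-pym}). So they satisfy the
countable chain condition, as compact topological groups do. The general case is the subject of another
question associated with Kunen (cf.\ \cite{kunen, vm, arh-vm}).

\begin{question}\label{q-ccc}
Does every compact right topological group satisfy the countable chain condition?
\end{question}

The answer is negative, because the difference between homogeneous compact spaces and compact right topological
groups disappears after multiplication by a compact abelian group. Here $\T$ denotes the circle group.

\begin{theorem}\label{main-group}
Let $X$ be a homogeneous compact space of weight at most $\kappa$, where $\kappa$ is infinite.
\begin{enumerate}
\item If $X$ is zero-dimensional, then $X\times\{0,1\}^\kappa$ is homeomorphic to a right topological group.
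\item If $\kappa\geq\cc$, then $X\times\T^\kappa$ is homeomorphic to a right topological group.
\end{enumerate}
In both cases the group can be taken to be algebraically free.
\end{theorem}
\begin{proof}
Let $P$ be the product in question. By Proposition \ref{construction} there is a free group $\Gamma$ of
homeomorphisms of $P$ which acts freely and transitively. Fix $p\in P$. For $z\in P$ let $\gamma_z$ be the
only element of $\Gamma$ with $\gamma_z(p)=z$, and put $y\cdot z=\gamma_z(y)$.
Then $\gamma_{y\cdot z}=\gamma_z\gamma_y$, so $z\mapsto\gamma_z^{-1}$ is an isomorphism of $(P,\cdot)$ onto $\Gamma$.
The right translation by $z$ is the homeomorphism $\gamma_z$.
\end{proof}

\begin{corollary}\label{cor}$ $
\begin{enumerate}
\item For every nonempty zero-dimensional compact $Z$ there is a zero-dimensional compact right topological group $H$
such that $Z\times H$ is homeomorphic to $H$. In particular $Z$ is a retract and an open image of $H$.
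\item Every nonempty compact space is a continuous image of a compact right topological group.
\item There are compact right topological groups of arbitrarily large cellularity. Those of uncountable cellularity carry no Radon
probability measure invariant under right translations.
\end{enumerate}
\end{corollary}
\begin{proof}
The two-point space occurs $\lambda$ times in $H_\lambda$, so $H_\lambda$ is homeomorphic to
$H_\lambda\times\{0,1\}^\lambda$. Thus (1) follows from Theorems \ref{main} and \ref{main-group}.
Every compact space is a continuous image of a zero-dimensional one, which gives (2).
For (3) apply (1) to the one-point compactification of a large discrete space.
The support of a right invariant Radon probability measure is nonempty and right invariant, so it is the whole group.
This is impossible if there are uncountably many pairwise disjoint nonempty open sets.
\end{proof}

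If one forgets the group structure, items (2) and (3) concern van Douwen's problems on continuous images and on the
cellularity of homogeneous compact spaces; the examples in the literature have cellularity at most $\cc$
(see \cite{carlson, milovich}). Our subject is the product decomposition and the group structure.
Neither of them is provided by a continuous surjection from a homogeneous space, or even by a retraction.

We now describe the method and the plan of the paper. In \cite{ks} Koszmider and Silber construct an
indecomposable Banach space $C(K)$ containing a Banach space given in advance. We use no theorem
of that paper, but the second half of our argument adapts one of its ideas.

One step of the first half resembles abundance (\cite[Subsection 4.3]{ks}). To obtain a property at all points of a
compact space, one does not treat the points one by one. Instead one supplies so many disjoint functions
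that, whichever points are chosen, one of the functions vanishes at them.
In Section 3 we prove a similar statement for maps into a Cantor cube: if any two of the maps are disjoint in just one suitably chosen
pair of coordinates, then at each point one of the maps vanishes in all coordinates.
For a given $z\in Z$ this leads to a compact space $W$ and maps $W\to Z$ whose fibers over $z$ cover $W$.
A covering of a similar kind occurs in the example of Kunen, van Mill and Mills \cite{kvmm} of a compact space
covered by nowhere dense closed $P$-sets.

The main difficulty is to make all these maps projections of product decompositions of $W$.
The value of each map must then be movable freely, continuously and reversibly, while
disjointness is maintained. This is achieved in Section 4 by an action of wreath product type, in which
changing one coordinate permutes the others. In Section 5 we deduce Theorem \ref{main} using
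Pe\l czy\'nski's decomposition method \cite{pelczynski}.

The idea adapted in the second half is the form given in \cite[Subsection 4.5]{ks} to a lemma of Haydon \cite{haydon}.
It allows a transfinite recursion to run above an object which already has full size. At each step the new generator is taken
from a large supply of candidates, and the earlier commitments exclude too few of them to matter.
In \cite{ks} the commitments say that certain pairs of sets are not separated. Ours say that certain
homeomorphisms have no fixed points. The corresponding lemma is proved in Section 6, and the recursion is
carried out in Section 7. Reaching sharp transitivity by adjoining free generators one at a time is
familiar for abstract permutation groups (see e.g.\ \cite{rst}); here the generators have to be homeomorphisms.
Sections 6 and 7 do not depend on Sections 3--5.

Our proof of Theorem \ref{main} raises the weight infinitely many times, and we do not know whether this is necessary.

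\begin{question}
What is the least weight of a compact space $Y$ such that $\beta\N\times Y$ is homogeneous?
\end{question}

By \cite{vd} and Theorem \ref{main}, this cardinal is bigger than $\cc$ and at most $\beth_\omega$.
For Question \ref{q-ccc} the least weight of a counterexample is easy to find.

\begin{remark}
Add to the Cantor set isolated duplicates of $\omega_1$ of its points, as in the Alexandroff duplicate.
The resulting space $Z$ is compact, zero-dimensional and first countable, and its weight and cellularity are $\omega_1$.
By \cite{dow-pearl} the space $Z^\omega$ is homogeneous. So by Theorem \ref{main-group} the space
$Z^\omega\times\{0,1\}^{\omega_1}$ is a compact right topological group of weight $\omega_1$ which fails
the countable chain condition.
\end{remark}

\section{Notation and terminology}

We work in {\sf ZFC}. All topological spaces are assumed to be Hausdorff and nonempty.
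A space is zero-dimensional if its clopen sets form a base. For an infinite cardinal $\mu$, the
zero-dimensional compact spaces of weight at most $\mu$ are, up to homeomorphism, the closed subspaces
of $\{0,1\}^\mu$. The cellularity of a space is the supremum of the cardinalities of its families of pairwise disjoint
nonempty open sets. A cardinal $\lambda$ is a strong limit if $2^\mu<\lambda$ for all $\mu<\lambda$.
We write $\cc=2^\omega$, and $f|A$ for the restriction of $f$ to $A$.

A pointed space is a pair $(X,x)$ with $x\in X$. We write $(X,x)\cong(Y,y)$ if some homeomorphism of $X$ onto $Y$
sends $x$ to $y$. The product of pointed spaces $(X_t,x_t)$, $t\in T$, is $\prod_{t\in T}X_t$ with the
point $(x_t)_{t\in T}$. Permuting or regrouping the terms does not change such a product up to $\cong$.

We regard $\{0,1\}=\Z/2\Z$, $\T=\R/\Z$ and their powers as compact abelian groups, written additively.
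All other groups are written multiplicatively and act on the left. Free products are free products of abstract groups
and carry no topology. An action is free if no element other than the identity has a fixed point.

\section{Abundant families of maps}

In this section and the next, $\mu$ is a fixed infinite cardinal and $K$ is the compact group $\{0,1\}^\mu$.
We borrow the following term from \cite{ks} for the property of abundant families which matters here.

\begin{definition}
A family $(g_j)_{j\in J}$ of maps from a set $\Omega$ into $K$ is called abundant if for every $w\in\Omega$
there is $j\in J$ such that $g_j(w)=0$.
\end{definition}

\begin{lemma}\label{abundant}
There are a set $J$ of cardinality $2^\mu$ and ordinals $\alpha(j,l)<\mu$, defined for all ordered pairs of distinct
$j,l\in J$, with the following property. Suppose that $(g_j)_{j\in J}$ is a family of maps from a set $\Omega$ into $K$,
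and that for all $w\in\Omega$ and all distinct $j,l\in J$ we have
\begin{equation}\label{disjoint}
g_j(w)(\alpha(j,l))=0\quad\text{or}\quad g_l(w)(\alpha(l,j))=0.
\end{equation}
Then $(g_j)_{j\in J}$ is abundant.
\end{lemma}
\begin{proof}
Let $J$ be the disjoint union of $\mu$ and the set of all functions from $\mu$ to $\mu$.
For $\xi<\mu$ and $f:\mu\to\mu$ put
$$\alpha(\xi,f)=f(\xi),\qquad \alpha(f,\xi)=\xi.$$
For the remaining pairs put $\alpha(j,l)=0$.

Suppose that $w\in\Omega$ and $g_j(w)\neq0$ for every $j\in J$. Choose $c:J\to\mu$ such that
$g_j(w)(c(j))=1$ for every $j$. Let $f=c|\mu$ and $\xi=c(f)$. Then $\alpha(\xi,f)=c(\xi)$ and
$\alpha(f,\xi)=c(f)$, so (\ref{disjoint}) fails for $j=\xi$ and $l=f$.
\end{proof}

We fix such $J$ and $\alpha$ until the end of Section 4.

\section{Actions of free products on Cantor cubes}

\subsection{The set of coordinates}

For $j\in J$ let $K_j=\{[j,a]:a\in K\}$ be a copy of the group $K$, so that $[j,a][j,b]=[j,a+b]$.
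Each $[j,a]$ is its own inverse. Let $G$ be the free product of the groups $K_j$, $j\in J$.
For a finite $F\subseteq J$ let $G_F$ be the subgroup of $G$ generated by $\bigcup_{j\in F}K_j$, and let
$$N_F=\{a\in K: a(\alpha(j,l))=0\text{ for all distinct }j,l\in F\}.$$
Then $N_F$ is an open subgroup of $K$, and $G$ is the directed union of the groups $G_F$.

\begin{definition}\label{def-S}
For $l\in J$ let $S_l$ be the subgroup of $G$ generated by
\begin{enumerate}[(a)]
\item the elements of $K_l$, and
\item the elements $p^{-1}[m,a]p$, where $F\subseteq J$ is finite, $l,m\in F$, $p\in G_F$ and $a\in N_F$.
\end{enumerate}
Let $I_l=G/S_l$ be the set of left cosets, and let $o_l\in I_l$ be the coset $S_l$.
Let $I$ be the disjoint union of the sets $I_l$, $l\in J$, with $G$ acting by left multiplication.
For a finite $F\subseteq J$ put
$$I(F)=\{po_k: p\in G_F,\ k\in F\}.$$
\end{definition}

Thus each $I_l$ is $G$-invariant and the stabilizer of $o_l$ is $S_l$. Since $|G|=|J|=2^\mu$, we have $|I|\leq 2^\mu$.

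\begin{lemma}\label{stabilizers}
Let $m\in J$.
\begin{enumerate}
\item Every element of $K_m$ fixes $o_m$.
\item If $F\subseteq J$ is finite, $m\in F$ and $a\in N_F$, then $[m,a]$ fixes every element of $I(F)$.
\item For every $i\in I$ the map $a\mapsto[m,a]i$ is locally constant on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) holds because $K_m\subseteq S_m$. If $k\in F$ and $p\in G_F$, then $p^{-1}[m,a]p\in S_k$ by
Definition \ref{def-S} (b), so $[m,a]po_k=po_k$. This proves (2). For (3) choose a finite $F$ such that
$m\in F$ and $i\in I(F)$. By (2) the map in question is constant on each coset of $N_F$.
\end{proof}

\subsection{The affine action}

We now let $G$ act on the Cantor cube $K^I$, whose zero will be denoted by $\zero$.
For $m\in J$, $a\in K$ and $w\in K^I$ define $[m,a]\cdot w\in K^I$ by
\begin{equation}\label{action}
([m,a]\cdot w)([m,a]i)=
\begin{cases}
w(i)+a&\text{if } i=o_m,\\
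w(i)&\text{if } i\in I\setminus\{o_m\}.
\end{cases}
\end{equation}
By Lemma \ref{stabilizers} (1), this operation adds $a$ to the coordinate $o_m$ and permutes the other
coordinates among themselves. Hence (\ref{action}) defines an action of $K_m$ on $K^I$. As $G$ is the free
product of the groups $K_m$, these actions extend to an action $(\gamma,w)\mapsto\gamma\cdot w$ of $G$.

\begin{lemma}\label{affine}$ $
\begin{enumerate}
\item For every $m\in J$ the map $(a,w)\mapsto[m,a]\cdot w$ from $K\times K^I$ to $K^I$ is continuous.
In particular $G$ acts on $K^I$ by homeomorphisms.
\item For all $\gamma\in G$, $w\in K^I$ and $i\in I$ we have
$$(\gamma\cdot w)(\gamma i)=w(i)+(\gamma\cdot\zero)(\gamma i).$$
\item If $F\subseteq J$ is finite and $p\in G_F$, then $p\cdot\zero$ vanishes outside $I(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinate $o_m$ of $[m,a]\cdot w$ is $w(o_m)+a$. For $i\neq o_m$ the coordinate $i$ is $w([m,a]i)$,
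which is continuous in $(a,w)$ by Lemma \ref{stabilizers} (3). This gives (1).

By (\ref{action}) and induction on the length of $\gamma$, the difference $(\gamma\cdot w)(\gamma i)-w(i)$
does not depend on $w$. This gives (2).

The set $I(F)$ is $G_F$-invariant and contains $o_m$ for each $m\in F$. So by (\ref{action}) the set of all
$w\in K^I$ vanishing outside $I(F)$ is $G_F$-invariant. It contains $\zero$, which gives (3).
\end{proof}

\subsection{Disjointness on the orbit of zero}

The groups $S_l$ were made large in order to obtain continuity. The next lemma shows that they are not too large:
an element of $S_l$ may permute the coordinates in $I_j$, but it does not alter their values at $\alpha(j,l)$.

\begin{lemma}\label{preservation}
Suppose that $j,l\in J$ are distinct and $s\in S_l$. Then for all $w\in K^I$ and $i\in I_j$ we have
$$(s\cdot w)(si)(\alpha(j,l))=w(i)(\alpha(j,l)).$$
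\end{lemma}
\begin{proof}
For $w,w'\in K^I$ write $w\sim w'$ if $w(i)(\alpha(j,l))=w'(i)(\alpha(j,l))$ for all $i\in I_j$.
By Lemma \ref{affine} (2) it is enough to prove that $s\cdot\zero\sim\zero$.
The same lemma and the invariance of $I_j$ show that $w\sim w'$ implies $\gamma\cdot w\sim\gamma\cdot w'$ for every $\gamma\in G$.
Therefore $\{\gamma\in G:\gamma\cdot\zero\sim\zero\}$ is a subgroup of $G$, and we only need to check that it contains
the generators of $S_l$.

If $s\in K_l$, then $s\cdot\zero$ vanishes outside $\{o_l\}$. Since $o_l\notin I_j$, we get $s\cdot\zero\sim\zero$.

Now let $s=p^{-1}[m,a]p$, where $F\subseteq J$ is finite, $l,m\in F$, $p\in G_F$ and $a\in N_F$.
Put $u=p\cdot\zero$. By Lemma \ref{stabilizers} (2) the element $[m,a]$ fixes $I(F)$ pointwise.
So it permutes $I\setminus I(F)$, and on that set $u$ vanishes by Lemma \ref{affine} (3). It follows from (\ref{action}) that
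$[m,a]\cdot u$ is obtained from $u$ by adding $a$ to the coordinate $o_m$, with no other change.

If $m\neq j$, then $o_m\notin I_j$. If $m=j$, then both $j$ and $l$ belong to $F$, and so $a(\alpha(j,l))=0$
by the definition of $N_F$. In either case $[m,a]\cdot u\sim u$. Applying $p^{-1}$ we obtain $s\cdot\zero\sim\zero$.
\end{proof}

\begin{lemma}\label{orbit}
Suppose that $j,l\in J$ are distinct, $\gamma\in G$ and $w=\gamma\cdot\zero$. Then
$$w(o_j)(\alpha(j,l))=0\quad\text{or}\quad w(o_l)(\alpha(l,j))=0.$$
\end{lemma}
\begin{proof}
Write $\gamma=\gamma_n\cdots\gamma_1$, where each $\gamma_r$ belongs to one of the groups $K_m$.
For $0\leq r\leq n$ put
$$w_r=(\gamma_r\cdots\gamma_1)\cdot\zero,\qquad \delta_r=\gamma_n\cdots\gamma_{r+1}.$$
So $w_0=\zero$, $\delta_n$ is the identity, and $w=\delta_r\cdot w_r$ for every $r$.
Let $t\leq n$ be the least number such that $\delta_t\in S_j\cup S_l$.
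The statement is symmetric in $j$ and $l$, so we may assume that $\delta_t\in S_l$.

Put $i_r=\delta_r^{-1}o_j\in I_j$. Then $i_{r+1}=\gamma_{r+1}i_r$ for $r<n$.
If $r<t$, then $\delta_r\notin S_j$, and so $i_r\neq o_j$. As $i_r\in I_j$, it follows that $i_r\neq o_m$
for every $m\in J$. Hence (\ref{action}) gives
$$w_{r+1}(i_{r+1})=w_r(i_r)\quad\text{for all } r<t.$$
Consequently $w_t(i_t)=w_0(i_0)=0$. Lemma \ref{preservation}, applied to $s=\delta_t$, now yields
$$w(o_j)(\alpha(j,l))=(\delta_t\cdot w_t)(\delta_ti_t)(\alpha(j,l))=w_t(i_t)(\alpha(j,l))=0.$$
\end{proof}

\begin{proposition}\label{omega}
There is a closed $G$-invariant set $\Omega\subseteq K^I$ containing $\zero$ such that
for every $w\in\Omega$ there is $j\in J$ with $w(o_j)=0$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the closure of the orbit $G\cdot\zero$. It is $G$-invariant by Lemma \ref{affine} (1).
For fixed $j$ and $l$, the alternative in Lemma \ref{orbit} defines a clopen subset of $K^I$, so it
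holds at all points of $\Omega$. This means that the maps $g_j:\Omega\to K$ given by $g_j(w)=w(o_j)$ satisfy (\ref{disjoint}).
By Lemma \ref{abundant} they form an abundant family.
\end{proof}

\section{Homogeneity of products}

\begin{proposition}\label{absorb}
Suppose that $\mu$ is an infinite cardinal, $Z$ is a zero-dimensional compact space of weight at most $\mu$, and $z\in Z$.
Then there is a zero-dimensional compact space $W$ of weight at most $2^\mu$ with the following property:
for every $w\in W$ there is a pointed compact space $(Y,y)$ such that
$$(W,w)\cong(Z,z)\times(Y,y).$$
\end{proposition}
\begin{proof}
We use the notation of Section 4 for the cardinal $\mu$. After embedding $Z$ into $K$ and translating,
we may assume that $Z$ is a closed subset of $K$ and $z=0$. Let $\Omega$ be as in Proposition \ref{omega} and put
$$W=\Omega\cap Z^I.$$
This set is closed in $K^I$ and contains $\zero$. So it is a nonempty zero-dimensional compact space,
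and its weight is at most $\mu\cdot|I|\leq2^\mu$.

Let $w\in W$. Choose $j\in J$ such that $w(o_j)=0$ and put
$$Y=\{v\in W: v(o_j)=0\}.$$
Then $Y$ is compact and $w\in Y$.

Let $v\in W$ and $a\in K$. The point $[j,a]\cdot v$ belongs to $\Omega$. Its coordinate $o_j$ is $v(o_j)+a$, and each of its other
coordinates is a coordinate of $v$ and so lies in $Z$. Hence $[j,a]\cdot v\in W$ whenever $v(o_j)+a\in Z$.
It follows that the formulas
$$\Phi(a,v)=[j,a]\cdot v,\qquad \Psi(v)=\big(v(o_j),\,[j,v(o_j)]\cdot v\big)$$
define maps $\Phi:Z\times Y\to W$ and $\Psi:W\to Z\times Y$. They are continuous by Lemma \ref{affine} (1).
They are inverse to each other, because $\Phi(a,v)(o_j)=a$ and each $[j,a]$ is its own inverse.
Finally $\Phi(0,w)=w$, so $(W,w)\cong(Z,z)\times(Y,w)$.
\end{proof}

\begin{proposition}\label{homogeneous}
For every uncountable strong limit cardinal $\lambda$ the space $H_\lambda$ of Theorem \ref{main} is homogeneous.
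\end{proposition}
\begin{proof}
Write $H=H_\lambda=\prod_{t\in T}Z_t$, where $|T|=\lambda$. Let $x=(x_t)_{t\in T}$ and $y=(y_t)_{t\in T}$ be points of $H$.
For each $t\in T$ choose an infinite $\mu_t<\lambda$ not smaller than the weight of $Z_t$. Let $W_t$ be the space
given by Proposition \ref{absorb} for $\mu_t$ and $(Z_t,y_t)$. Its weight is at most $2^{\mu_t}<\lambda$, so
$Z_s$ is homeomorphic to $W_t$ for $\lambda$ many $s\in T$. Since $|T\times\N|=\lambda$, there is an injection
$e:T\times\N\to T$ such that $Z_{e(t,n)}$ is homeomorphic to $W_t$ for all $t$ and $n$.

The conclusion of Proposition \ref{absorb} holds at every point of $W_t$. So, whatever the coordinates of $x$ are,
there are pointed spaces $(Y_{t,n},u_{t,n})$ such that
$$(Z_{e(t,n)},x_{e(t,n)})\cong(Z_t,y_t)\times(Y_{t,n},u_{t,n}).$$
Let $(R,r)$ be the product of all the spaces $(Y_{t,n},u_{t,n})$ and of all $(Z_s,x_s)$ with $s$ outside the range of $e$.
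Regrouping the terms we obtain
$$(H,x)\cong(H,y)^{\N}\times(R,r).$$
Since $(H,y)\times(H,y)^\N\cong(H,y)^\N$, this gives $(H,x)\cong(H,y)\times(H,x)$.
Exchanging the roles of $x$ and $y$ we also get $(H,y)\cong(H,x)\times(H,y)$. Therefore $(H,x)\cong(H,y)$.
\end{proof}

\section{Extensions of free actions}

In this section and the next, $\kappa$ is an infinite cardinal and $X$ is a homogeneous compact space of weight at most $\kappa$.
We treat the two parts of Theorem \ref{main-group} together, so we assume one of the following.
\begin{enumerate}[(A)]
\item $X$ is zero-dimensional, $V=\{0,1\}^\kappa$ and $D=\{0,1\}$.
\item $\kappa\geq\cc$, $V=\T^\kappa$ and $D=[0,1]$.
\end{enumerate}
In both cases $V$ is a compact abelian group of weight $\kappa$ and cardinality $2^\kappa$, and $|D|\leq\kappa$.
Also, for every $\sigma\in V$ there is a continuous map $\hat\sigma:D\to V$ with $\hat\sigma(0)=0$ and $\hat\sigma(1)=\sigma$.
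Put
$$P=X\times V^\kappa.$$
This space is homeomorphic to $X\times V$. Since $|X|\leq2^\kappa$, we have $|P|=2^\kappa$.
The coordinates of a point $y\in P$ will be denoted by $y_X\in X$ and $y_\xi\in V$ for $\xi<\kappa$.

\subsection{Small homeomorphisms}

\begin{definition}
For a homeomorphism $h$ of $P$ onto itself put
$$\Delta(h)=\{h(y)_\xi-y_\xi: y\in P,\ \xi<\kappa\}\subseteq V.$$
We say that $h$ is small if $|\Delta(h)|\leq\kappa$.
\end{definition}

We have $\Delta(gh)\subseteq\Delta(g)+\Delta(h)$ and $\Delta(h^{-1})=-\Delta(h)$, so the small homeomorphisms form a group.
We will obtain small homeomorphisms as skew products. Let us say that a function $f$ on $P$ is \emph{determined below} $\xi<\kappa$
if $f(y)$ depends only on $y_X$ and $(y_\eta)_{\eta<\xi}$.

\begin{lemma}\label{skew}
Suppose that $g$ is a homeomorphism of $X$ onto itself, and that for each $\xi<\kappa$ the map $f_\xi:P\to V$ is continuous and
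determined below $\xi$. Then the formulas
$$h(y)_X=g(y_X),\qquad h(y)_\xi=y_\xi+f_\xi(y)$$
define a homeomorphism $h$ of $P$ onto itself.
\end{lemma}
\begin{proof}
The map $h$ is continuous. Given $y'\in P$, the equation $h(y)=y'$ says that $y_X=g^{-1}(y'_X)$ and
$y_\xi=y'_\xi-f_\xi(y)$ for all $\xi<\kappa$. By transfinite recursion on $\xi$ it has exactly one solution.
So $h$ is a continuous bijection of a compact space onto itself.
\end{proof}

\begin{lemma}\label{separating}
There are continuous functions $\phi_\xi:P\to D$ for $\xi<\kappa$ such that
\begin{enumerate}
\item each $\phi_\xi$ is determined below $\xi$,
\item for every $y\in P$ and every finite $E\subseteq P\setminus\{y\}$ there is $\xi<\kappa$ such that
$\phi_\xi(y)=1$ and $\phi_\xi|E=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each finite $s\subseteq\kappa$ fix a base of $X\times V^s$ of cardinality at most $\kappa$.
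In case (A) we may assume that it consists of clopen sets, and we take their characteristic functions.
In case (B), for each pair of basic sets $B,B'$ with $\overline B\subseteq B'$ we take a continuous function into $[0,1]$
which is $1$ on $B$ and $0$ outside $B'$. Compose these functions with the projections of $P$ onto the spaces $X\times V^s$,
and list all the resulting functions as $(\psi_\eta)_{\eta<\kappa}$.

If $y$ and $E$ are as in (2), then one of these projections separates $y$ from all points of $E$. So some $\psi_\eta$ is $1$ at $y$
and $0$ on $E$. Each $\psi_\eta$ is determined below $\xi$ for $\kappa$ many $\xi<\kappa$. Hence we can recursively choose
distinct ordinals $\xi_\eta<\kappa$ such that $\psi_\eta$ is determined below $\xi_\eta$.
Put $\phi_{\xi_\eta}=\psi_\eta$, and $\phi_\xi=0$ for all other $\xi$.
\end{proof}

\subsection{A lemma of Haydon type for homeomorphisms}

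In the following lemma fixed points have to be avoided at all $2^\kappa$ points of $P$, while there are only $2^\kappa$
candidates for the new homeomorphism. This is possible because we count displacements rather than points.

\begin{lemma}\label{step}
Suppose that $\Gamma$ is a group of small homeomorphisms of $P$ which acts freely, and that $|\Gamma|<2^\kappa$.
Let $p,q\in P$ and $q\notin\Gamma p$. Then there is a small homeomorphism $h$ of $P$ such that
\begin{enumerate}
\item $h(p)=q$,
\item the free product $\Gamma*\langle\tau\rangle$ of $\Gamma$ and an infinite cyclic group acts freely on $P$, where $\tau$ acts as $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be the subgroup of $V$ generated by the sets $\Delta(\gamma)$ for $\gamma\in\Gamma$ and the elements
$q_\xi-p_\xi$ for $\xi<\kappa$. Then $|U|\leq\kappa\cdot|\Gamma|<2^\kappa$, so there is $\sigma\in V\setminus U$.
With $\phi_\xi$ as in Lemma \ref{separating} put
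$$f_\xi(y)=
\begin{cases}
q_\xi-p_\xi+\hat\sigma(\phi_\xi(y))&\text{if }\phi_\xi(p)=0,\\
q_\xi-p_\xi&\text{otherwise.}
\end{cases}$$
Since $X$ is homogeneous, there is a homeomorphism $g$ of $X$ with $g(p_X)=q_X$.
Let $h$ be obtained from $g$ and $(f_\xi)_{\xi<\kappa}$ by Lemma \ref{skew}.
Then $h(p)=q$, and $h$ is small because $|D|\leq\kappa$.

To prove (2), consider the graph whose vertices are the $\Gamma$-orbits and which has, for every $y\in P$, one
edge $e_y$ directed from $\Gamma y$ to $\Gamma h(y)$. Loops and multiple edges are allowed, and walks
may traverse edges in either direction.

\vskip 6pt
\noindent{\bf Step 1. The graph has no cycles.}
Suppose that there is a closed walk of length $n\geq1$ along distinct edges $e_{y^1},\dots,e_{y^n}$.
Let $\varepsilon_r=1$ if $e_{y^r}$ is traversed forwards and $\varepsilon_r=-1$ otherwise.
For each $\xi<\kappa$ the map $y\mapsto y_\xi+U\in V/U$ is constant on $\Gamma$-orbits, so it is a function of the vertex.
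Along the edge $e_y$ it changes by $f_\xi(y)+U$. As the walk is closed, we obtain
\begin{equation}\label{cycle}
\sum_{r=1}^n\varepsilon_rf_\xi(y^r)\in U\quad\text{for every }\xi<\kappa.
\end{equation}
The edge $e_p$ is not a loop, because $q\notin\Gamma p$. So there is $k$ such that $y^k\neq p$.
By Lemma \ref{separating} there is $\xi<\kappa$ such that $\phi_\xi(y^k)=1$, while $\phi_\xi$ vanishes at $p$ and
at $y^r$ for all $r\neq k$. For this $\xi$ the sum in (\ref{cycle}) belongs to $\varepsilon_k\sigma+U$.
This contradicts $\sigma\notin U$.

\vskip 6pt
\noindent{\bf Step 2. The action is free.}
Suppose that an element $u\neq1$ of $\Gamma*\langle\tau\rangle$ fixes a point $y\in P$.
Since $\Gamma$ acts freely, $u\notin\Gamma$. So we can write
$$u=\gamma_n\tau^{\varepsilon_n}\gamma_{n-1}\cdots\gamma_1\tau^{\varepsilon_1}\gamma_0,$$
where $n\geq1$, $\gamma_r\in\Gamma$, $\varepsilon_r=\pm1$, and $\gamma_r\neq1$ whenever $1\leq r<n$ and
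$\varepsilon_{r+1}=-\varepsilon_r$. Apply the letters of $u$ to $y$ one after another, from the right.
The letters $\gamma_r$ do not change the vertex. The letter $\tau$ applied to a point $z$ traverses $e_z$ forwards, and
$\tau^{-1}$ applied to $z$ traverses $e_{h^{-1}(z)}$ backwards. We obtain a closed walk of length $n$.

By Step 1 this walk must backtrack. That is, for some $1\leq r<n$ its steps $r$ and $r+1$ traverse the same edge in opposite directions.
In particular $\varepsilon_{r+1}=-\varepsilon_r$, and so $\gamma_r\neq1$. Let $z$ be the point reached just after the letter $\tau^{\varepsilon_r}$.
If $\varepsilon_r=1$, the two edges are $e_{h^{-1}(z)}$ and $e_{h^{-1}(\gamma_r(z))}$.
If $\varepsilon_r=-1$, they are $e_z$ and $e_{\gamma_r(z)}$. In both cases $\gamma_r(z)=z$, which is impossible
since $\Gamma$ acts freely.
\end{proof}

\section{The construction of the group}

\begin{proposition}\label{construction}
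In each of the cases {\rm(A)} and {\rm(B)} of Section 6 there is a free group of homeomorphisms of $P$ which acts
freely and transitively.
\end{proposition}
\begin{proof}
Fix $p\in P$ and an enumeration $P=\{q^\nu:\nu<2^\kappa\}$. We construct an increasing sequence
$(B_\nu)_{\nu\leq2^\kappa}$ of sets of small homeomorphisms of $P$. Writing $\Gamma_\nu$ for the group generated by $B_\nu$, we require that
\begin{enumerate}[(i)]
\item $|B_\nu|\leq|\nu|$,
\item $\Gamma_\nu$ is freely generated by $B_\nu$ and acts freely on $P$,
\item $q^\eta\in\Gamma_\nu p$ for every $\eta<\nu$.
\end{enumerate}
Let $B_0=\emptyset$. At limit stages take unions. This preserves (i) and (iii), and it preserves (ii) because a word involves only
finitely many generators.

Suppose that $B_\nu$ has been defined for some $\nu<2^\kappa$. If $q^\nu\in\Gamma_\nu p$, put $B_{\nu+1}=B_\nu$.
Otherwise note that $\Gamma_\nu$ consists of small homeomorphisms and $|\Gamma_\nu|\leq\max(|\nu|,\omega)<2^\kappa$.
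So we can apply Lemma \ref{step} to $\Gamma_\nu$, $p$ and $q^\nu$ to obtain $h$, and we put $B_{\nu+1}=B_\nu\cup\{h\}$.
A free action is faithful, so Lemma \ref{step} (2) identifies $\Gamma_{\nu+1}$ with $\Gamma_\nu*\langle\tau\rangle$ and gives (ii).
Condition (iii) follows from $h(p)=q^\nu$, and (i) is clear.

By (ii) and (iii) the group $\Gamma_{2^\kappa}$ is as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arh} A. V. Arhangel'ski\u{\i}, \emph{Topological homogeneity. Topological groups and their continuous images},
Russian Math. Surveys 42 (1987), no. 2, 83--131.

\bibitem{arh-vm} A. V. Arhangel'ski\u{\i}, J. van Mill, \emph{Topological homogeneity}, in: Recent Progress in General
Topology III, Atlantis Press, 2014, 1--68.

\bibitem{carlson} N. Carlson, \emph{A survey of cardinality bounds on homogeneous topological spaces}, arXiv:2007.14326.

\bibitem{vd} E. K. van Douwen, \emph{Nonhomogeneity of products of preimages and $\pi$-weight},
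Proc. Amer. Math. Soc. 69 (1978), 183--192.

\bibitem{dow-pearl} A. Dow, E. Pearl, \emph{Homogeneity in powers of zero-dimensional first-countable spaces},
Proc. Amer. Math. Soc. 125 (1997), 2503--2510.

\bibitem{haydon} R. Haydon, \emph{A non-reflexive Grothendieck space that does not contain $\ell_\infty$},
Israel J. Math. 40 (1981), 65--73.

\bibitem{ks} P. Koszmider, Z. Silber, \emph{On subspaces of indecomposable Banach spaces}, arXiv:2408.12382.

\bibitem{kunen} K. Kunen, \emph{Large homogeneous compact spaces}, in: Open Problems in Topology,
North-Holland, 1990, 261--270.

\bibitem{kvmm} K. Kunen, J. van Mill, C. F. Mills, \emph{On nowhere dense closed $P$-sets},
Proc. Amer. Math. Soc. 78 (1980), 119--123.

\bibitem{vm} J. van Mill, \emph{Homogeneous compacta}, in: Open Problems in Topology II, Elsevier, 2007.

\bibitem{milnes-pym} P. Milnes, J. Pym, \emph{Haar measure for compact right topological groups},
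Proc. Amer. Math. Soc. 114 (1992), 387--393.

\bibitem{milovich} D. Milovich, \emph{Noetherian types of homogeneous compacta and dyadic compacta},
Topology Appl. 156 (2008), 443--464.

\bibitem{namioka} I. Namioka, \emph{Right topological groups, distal flows, and a fixed-point theorem},
Math. Systems Theory 6 (1972), 193--209.

\bibitem{pelczynski} A. Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960), 209--228.

\bibitem{rst} E. Rips, Y. Segev, K. Tent, \emph{A sharply $2$-transitive group without a non-trivial abelian normal subgroup},
J. Eur. Math. Soc. 19 (2017), 2895--2910.

\bibitem{shchepin} E. V. Shchepin, \emph{Topology of limit spaces of uncountable inverse spectra},
Russian Math. Surveys 31 (1976), no. 5, 155--191.

\bibitem{uspenskii} V. V. Uspenskii, \emph{For any $X$, the product $X\times Y$ is homogeneous for some $Y$},
Proc. Amer. Math. Soc. 87 (1983), 187--188.

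\end{thebibliography}

\end{document}
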